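\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ds}{\mathsf D}
\newcommand{\Bs}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
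\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{From comparison principles to convergence:\\ a Lax equivalence theorem in $L^1$,\\ with applications to optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the flat torus, we prove that every order-preserving and mass-preserving scheme which is consistent with a smooth autonomous differential operator converges strongly in $L^1$. The operator may be arbitrarily degenerate, and no well-posedness theory for the limit equation is assumed. More generally, for a large class of translation-invariant operators, local or nonlocal, Kato's inequality on smooth functions is equivalent to the generation of a unique order- and mass-preserving semigroup. No range condition is needed. Consistency is both sufficient and necessary for convergence to this semigroup, and it gives algebraic error bounds. The proof uses a local median of the two solutions being compared as a smooth test function. Together with the comparison principle of L\'eger and Sylvestre, this yields the convergence of JKO schemes for general convex costs and for entropic costs built on L\'evy processes.
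\end{abstract}

\tableofcontents

\section{Introduction}

Many time discretizations satisfy a comparison principle: ordered data remain ordered after one step. An important instance is the Jordan--Kinderlehrer--Otto (JKO) scheme \cite{JKO},
\begin{equation}\label{eq:jko}
u\longmapsto\argmin_\nu\ \Tc(u,\nu)+\int f(\nu),
\end{equation}
where $\Tc$ is a transport cost. Extending work of Jacobs, Kim and Tong \cite{JKT}, L\'eger and Sylvestre \cite{LS} proved that this map preserves order for standard, entropic and unbalanced transport with any continuous ground cost. They point out that the order is inherited by limits as the time step vanishes. This leaves a basic question. Does a comparison principle force the limit to exist, and what determines it?

Crandall and Tartar \cite{CT} singled out two families of order-preserving maps. Those that commute with the addition of constants are contractions in $L^\infty$. For them the question is answered by the theorem of Barles and Souganidis \cite{BS}: a stable and consistent scheme converges, provided that viscosity solutions of the limit equation satisfy a comparison principle. Those that preserve mass are contractions in $L^1$. Their limits may develop shocks, and convergence has been proved for one class of equations at a time, each with its own theory of entropy solutions.

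This paper gives a general theorem for the second family. We work on the flat torus. A \emph{monotone scheme} is a family of order- and mass-preserving maps $T_\tau$, indexed by the time step $\tau$. It is \emph{consistent} with an operator $A$ if every smooth $\phi$ is an $L^1$ limit of functions $v_\tau$ with $(T_\tau v_\tau-v_\tau)/\tau\to A\phi$ in $L^1$. The scheme need not commute with translations.

\begin{theorem}[Theorem \ref{thm:local}]\label{thm:intro-local}
Suppose that a monotone scheme is consistent with $A\phi=F(\phi,D\phi,\dots,D^n\phi)$, where $F$ is smooth and $n$ is arbitrary. Then the scheme converges in $L^1$, locally uniformly in time, for all integrable data. The limit depends only on $A$ and on the datum. Moreover, the equation $\partial_tu=Au$ necessarily has the form
\begin{equation}\label{eq:pde}
\partial_tu=\dv a(u,\nabla u),\qquad \big(a(r,\xi)-a(r,\xi')\big)\cdot(\xi-\xi')\ge0 .
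\end{equation}
\end{theorem}

In contrast with \cite{BS}, nothing is assumed about the limit equation. Its well-posedness is part of the conclusion.

\subsection{Generation and convergence}

Theorem \ref{thm:intro-local} comes from a statement which does not refer to differential equations. We call an operator on smooth functions \emph{admissible} if it conserves mass, commutes with translations, and has two mild continuity properties (Definition \ref{def:admissible}). Every $\dv a(\phi,\nabla\phi)$ with $a\in C^1$ is admissible, with no growth or coercivity condition, and so are nonlinear operators of L\'evy type. The infinitesimal form of the comparison principle is \emph{Kato's inequality},
\begin{equation}\label{eq:kato}
\int_{\{\phi>\psi\}}(A\phi-A\psi)\le0\qquad\text{for smooth $\phi,\psi$ with }|\{\phi=\psi\}|=0 .
\end{equation}

\begin{theorem}[Theorems \ref{thm:generation}, \ref{thm:lax} and \ref{thm:rate}]\label{thm:intro-main}
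An admissible operator $A$ generates a semigroup of order- and mass-preserving maps if and only if it satisfies Kato's inequality. In that case:
\begin{enumerate}[(i)]
\item the semigroup is unique;
\item every monotone scheme consistent with $A$ converges to it;
\item every monotone scheme with closed convex domains that converges to it is consistent with $A$;
\item polynomial bounds on $A$ and on the consistency error give an error $O(\tau^\gamma)$ for data of bounded variation. The exponent $\gamma>0$ depends neither on the dimension nor on the degeneracy of $A$.
\end{enumerate}
\end{theorem}

Convergence also holds for uniformly bounded iterates in the presence of a space-dependent drift (Theorem \ref{thm:drift}).

Particular cases have a long history. For hyperbolic conservation laws, uniqueness is due to Kru\v zkov \cite{Kr}, and the convergence of monotone schemes to Kuznetsov \cite{Ku} and to Crandall and Majda \cite{CM}. Entropy theories were later built for degenerate diffusions that are linear in the gradient \cite{Ca,CP}, for certain doubly nonlinear \cite{ABK} and flux-limited \cite{ACM} equations, and for fractional diffusions \cite{CJ}. An algebraic rate for difference schemes for degenerate convection--diffusion equations in several dimensions was obtained in \cite{KRS}. The abstract theorems of Crandall and Liggett \cite{CL} and of Brezis and Pazy \cite{BP} require a range condition, that is, the solvability of $u-\lambda Au=g$ in the closure of the operator. In our setting this fails on smooth functions as soon as shocks are present. We know of no earlier convergence theorem for the whole class \eqref{eq:pde}, and of no earlier generation theorem in $L^1$ of this kind.

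The proof rests on one construction. To compare two approximate solutions $u$ and $v$, we minimize over $\phi$ the average of $\norm{u-\psi}_{L^1}+\norm{v-\psi}_{L^1}$, where $\psi$ runs over small horizontal and vertical shifts of $\phi$. The minimizer is a \emph{local median} of $u$ and $v$. After a small penalization it is smooth, however rough $u$ and $v$ are. By optimality, the signs of $u-\psi$ and $v-\psi$ cancel on average at each point. These signs are the factors that multiply $A\psi$ in the contraction inequalities, so the operator drops out of the estimate.

Several ingredients are borrowed. Testing against smooth functions goes back to B\'enilan's integral solutions \cite{Be}, and to the dissipative solutions of Portilheiro \cite{Po} and of Perthame and Souganidis \cite{PS}. The passage from $L^1$ to $L^2$ by way of subgraphs is Brenier's idea for hyperbolic equations \cite{Br}; see also \cite{Pe}. Averaging over shifts is related to Kuznetsov's lemma \cite{Ku} and to Krylov's shaking of coefficients \cite{Ky}. The proof of necessity adapts resolvent arguments from nonlinear semigroup theory (see \cite{Re}), and the classification of operators follows the axiomatic approach of \cite{AGLM}.

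\subsection{Applications to optimal transport}

By \cite{LS}, the standard and entropic JKO schemes are monotone. Their convergence is thus reduced to the computation of one step for smooth data.

\begin{theorem}[Theorem \ref{thm:jko}]\label{thm:intro-jko}
Let $f$ be smooth, strictly convex and superlinear. The scheme \eqref{eq:jko} converges strongly in $L^1$ in each of the following cases.
\begin{enumerate}[(I)]
\item Standard transport with cost $\tau h((x-y)/\tau)$, where $h$ is convex and superlinear and $h^*\in C^2$. The limit equation is $\partial_tu=\dv\big(u\,\nabla h^*(\nabla f'(u))\big)$.
\item Entropic transport relative to a symmetric L\'evy process with generator $\Lc$ and positive continuous transition densities. The limit equation is
\[
\partial_tu=e^{-f'(u)}\Lc\big(ue^{f'(u)}\big)-ue^{f'(u)}\Lc\big(e^{-f'(u)}\big).
\]
\end{enumerate}
\end{theorem}

Case (I) was studied by Agueh \cite{Ag} under growth and displacement convexity assumptions. For $\Lc=\Delta/2$, case (II) gives the additional linear diffusion identified by Baradat, Hraivoronska and Santambrogio \cite{BHS}. For vanishing regularization, see \cite{CDPS}, and \cite{BC} for a rate under convexity along generalized geodesics. Our argument needs neither geodesic convexity nor a compactness estimate.

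The results have limits. We treat only the torus, and the principal part of $A$ may not depend on $x$. Unbalanced transport is not covered, since it does not preserve mass. The exponent $\gamma$ is small and is not meant to be optimal.

\subsection{Organization of the paper}

Section \ref{sec:theory} contains the general theory. After the definitions and statements, we prove the median estimate and deduce generation and convergence from it. Section \ref{sec:applications} treats differential operators and JKO schemes.

\section{Monotone schemes and their limits}\label{sec:theory}

\subsection{Basic setting and main results}

Let $\T=\R^d/\mathbb Z^d$, and let $\norm\cdot$ denote the $L^1(\T)$ norm. Fix an open interval $I\subset\R$, possibly unbounded. We set
\[
\Xc=\{u\in L^1(\T):u\in\overline I\text{ a.e.}\},\qquad \Cc=C^\infty(\T;I),
\]
and give $\Cc$ the $C^\infty$ topology. It is a dense subset of $\Xc$ for the $L^1$ norm.

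\begin{definition}[Admissible operator]\label{def:admissible}
A continuous map $A\colon\Cc\to C(\T)$ is \emph{admissible} if:
\begin{enumerate}[({A}1)]
\item $\int A\phi=0$ for all $\phi\in\Cc$.
\item $A$ commutes with translations.
\item For each compact interval $J\subset I$ and each $R>0$, there is a function $\varpi_{J,R}(\kappa)$, tending to $0$ as $\kappa\to0$, such that
\[
\Big|\int g\,\big(A(\phi+k)-A\phi\big)\Big|\le\varpi_{J,R}(\kappa)\,\norm{\nabla g}
\]
whenever $g$ is smooth, $k$ is a constant with $|k|\le\kappa$, both $\phi$ and $\phi+k$ take values in $J$, and $\norm{\nabla\phi}_\infty\le R$.
\end{enumerate}
\end{definition}

By (A1) and (A2), $A$ vanishes on constants. Kato's inequality \eqref{eq:kato} is always understood for $\phi,\psi\in\Cc$.

\begin{example}\label{ex:quasilinear}
Let $a\in C^1(I\times\R^d;\R^d)$ and $A\phi=\dv a(\phi,\nabla\phi)$. Integration by parts gives (A3) with $\varpi_{J,R}(\kappa)=\kappa\max_{J\times \overline{B}_R}|\partial_ra|$, so $A$ is admissible. Suppose that $a$ is monotone in $\xi$, as in \eqref{eq:pde}. By Sard's theorem and the divergence theorem, for almost every small $k$,
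\[
\int_{\{\phi>\psi+k\}}\big(A\phi-A(\psi+k)\big)
=-\int_{\{\phi=\psi+k\}}\big(a(\phi,\nabla\phi)-a(\phi,\nabla\psi)\big)\cdot\frac{\nabla\phi-\nabla\psi}{|\nabla\phi-\nabla\psi|}\le0 .
\]
Letting $k\to0$ gives Kato's inequality.
\end{example}

\begin{definition}[Monotone scheme]
A \emph{monotone scheme} is a family of maps $T_\tau\colon D_\tau\to D_\tau$ which preserve order and mass, where each $D_\tau\subset\Xc$ is closed under $\wedge$ and $\vee$. The index $\tau$ ranges over $(0,1]$, or over a sequence tending to $0$. The scheme is \emph{consistent} with $A$ if, for every $\phi\in\Cc$,
\[
\Ec_\tau(\phi):=\inf_{v\in D_\tau}\Big(\norm{v-\phi}+\Big\lVert\frac{T_\tau v-v}\tau-A\phi\Big\rVert\Big)\longrightarrow0\qquad\text{as }\tau\to0 .
\]
Given $u^0_\tau\in D_\tau$, we write $u_\tau(t)=T_\tau^{\lceil t/\tau\rceil}u^0_\tau$.
\end{definition}

For a difference scheme, $D_\tau$ consists of piecewise constant functions, and $\Ec_\tau$ is controlled by the interpolation and truncation errors.

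\begin{definition}
We say that $A$ \emph{generates} a semigroup $(S_t)_{t\ge0}$ of order- and mass-preserving maps of $\Xc$ if $S_t\phi=\phi+tA\phi+o(t)$ in $L^1$ for every $\phi\in\Cc$. A scheme \emph{converges} to $(S_t)$ if each $u_0\in\Xc$ is a limit of elements $u_\tau^0\in D_\tau$, and if $u_\tau(t)\to S_tu_0$ in $L^1$, locally uniformly in $t\geq 0$, for all such choices.
\end{definition}

Integrating the inequality $(T_\tau v-T_\tau w)^+\le T_\tau(v\vee w)-T_\tau w$ gives the Crandall--Tartar estimate
\begin{equation}\label{eq:CT}
\int(T_\tau v-T_\tau w)^+\le\int(v-w)^+ .
\end{equation}
Thus $T_\tau$ is an $L^1$ contraction, and the same holds for $S_t$. By density of $\Cc$, the trajectories of a generated semigroup are continuous.

\begin{theorem}[Generation]\label{thm:generation}
For an admissible operator $A$, the following are equivalent:
\begin{enumerate}[(i)]
\item $A$ satisfies Kato's inequality;
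\item $A$ generates a semigroup;
\item some monotone scheme is consistent with $A$.
\end{enumerate}
The semigroup is then unique.
\end{theorem}

\begin{theorem}[Equivalence of consistency and convergence]\label{thm:lax}
Let $A$ be admissible and satisfy Kato's inequality, and let $(S_t)$ be its semigroup. Every monotone scheme consistent with $A$ converges to $(S_t)$. Conversely, a monotone scheme with closed convex domains which converges to $(S_t)$ is consistent with $A$.
\end{theorem}

\begin{theorem}[Rate]\label{thm:rate}
In the setting of Theorem \ref{thm:lax}, let $u_0\in BV(\T)$ take values in a compact subset of the interior of a compact interval $J\subset I$. Suppose that there are $C_*>0$, $\alpha\in(0,1]$ and an integer $N\ge1$ such that $\varpi_{J,R}(\kappa)\le C_*\kappa(1+R)^N$ and
\[
\norm{A\phi}_\infty+\tau^{-\alpha}\Ec_\tau(\phi)\le C_*(1+\norm\phi_{C^N})^N
\]
for all $\tau$ and all $\phi\in C^\infty(\T;J)$. Then there is $\gamma=\gamma(\alpha,N)>0$ such that, for every $t_*>0$ and all small $\tau$,
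\[
\sup_{t\le t_*}\norm{u_\tau(t)-S_tu_0}\le\norm{u^0_\tau-u_0}+C\tau^\gamma ,
\]
with $C$ independent of $\tau$.
\end{theorem}

The proofs occupy Sections \ref{sec:median}--\ref{sec:convergence}. One implication is elementary and does not use admissibility.

\begin{lemma}\label{lem:necessary}
If a monotone scheme is consistent with a map $A\colon\Cc\to C(\T)$, then $A$ satisfies (A1) and Kato's inequality.
\end{lemma}
\begin{proof}
Property (A1) follows from the conservation of mass. Let $v_\tau\to\phi$ and $w_\tau\to\psi$ be given by consistency. By \eqref{eq:CT},
\[
\int_{\{v_\tau>w_\tau\}}\big[(T_\tau v_\tau-v_\tau)-(T_\tau w_\tau-w_\tau)\big]\le\int(T_\tau v_\tau-T_\tau w_\tau)^+-\int(v_\tau-w_\tau)^+\le0 .
\]
If $|\{\phi=\psi\}|=0$, the indicator of $\{v_\tau>w_\tau\}$ converges in measure to that of $\{\phi>\psi\}$. Divide by $\tau$ and pass to the limit.
\end{proof}

\subsection{Medians}\label{sec:median}

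In this section $A$ is admissible and satisfies Kato's inequality.

\paragraph{Profiles.}
For $u\in L^1(\T)$, let $\chi_u(x,r)=\mathbf 1_{r<u(x)}$ be the indicator of its subgraph in $\T\times\R$. Then
\begin{equation}\label{eq:isometry}
\norm{\chi_u-\chi_v}_{L^2}^2=\norm{u-v} .
\end{equation}
A \emph{profile} is a measurable function $X\colon\T\times\R\to[0,1]$, nonincreasing in $r$, such that $X-\chi_0\in L^2$. We set
\[
\Ds(X,\psi)=\norm{X-\chi_\psi}_{L^2}^2,\qquad
\Bs(X,\psi)=\int_\T\big(2X(x,\psi(x))-1\big)A\psi(x)\,dx ,
\]
for bounded measurable $\psi$ and for $\psi\in\Cc$ respectively. When $X=\chi_u$, these are $\norm{u-\psi}$ and $\int\sgn(u-\psi)A\psi$, with the convention $\sgn0=-1$. Note that $\Bs$ is affine in $X$, and so is
\begin{equation}\label{eq:difference}
\Ds(X,\psi)-\Ds(X,\psi')=\int_\T\int_{\psi'(x)}^{\psi(x)}\big(1-2X(x,r)\big)\,dr\,dx .
\end{equation}

\paragraph{Averages over shifts.}
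Fix even smooth probability densities $\rho$ on $\R^d$ and $\theta$ on $\R$, supported in the unit balls. Let $\rho_\eps$ and $\theta_\kappa$ be their rescalings, and let $c_0=\int|\nabla\rho|$. For a functional $\Psi$, write
\[
\av{\Psi}_\phi=\iint\Psi\big(\phi(\cdot+z)+k\big)\,\rho_\eps(z)\theta_\kappa(k)\,dz\,dk .
\]
We abbreviate $\av{\Ds(X,\cdot)}_\phi$ to $\av{\Ds(X)}_\phi$, and likewise for $\Bs$. Because of the integration in $k$, $\av{\Bs(X)}_\phi$ is a continuous affine function of $X$ for the $L^2$ distance.

\paragraph{Parameters.}
Fix compact intervals $K=[m,M]$ and $J\subset I$, and a number $\eps_0\in(0,1]$ with $[m-2\eps_0,M+2\eps_0]\subset J$. Let $K'=[m-\eps_0,M+\eps_0]$. Fix a smooth convex function $\Gamma_0\ge0$ that vanishes on $K$ and satisfies $|\Gamma_0'|\ge1$ at both endpoints of $K'$. For $0<\kappa\le\eps\le\eps_0$, set
\[
\Gamma(r)=\Gamma_0(r)+\tfrac\eps2(r-m)^2,\qquad R=c_0/\eps^2,\qquad\varpi=\varpi_{J,R}(\kappa).
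\]
Let $\Mc$ be the set of $\phi\in C^\infty(\T;K')$ such that
\begin{equation}\label{eq:bounds}
\norm{\nabla\phi}_\infty\le R,\qquad\norm{D^j\phi}_\infty\le C_j(\eps\kappa)^{3-5j}\quad(j\ge1).
\end{equation}
The constants $C_j$ come from the next proof and do not depend on $\eps$ or $\kappa$. The set $\Mc'=\{\phi+k:\phi\in\Mc,\ |k|\le\kappa\}$ is compact in $\Cc$ and invariant under translations. We put $\Lambda=\max_{\psi\in\Mc'}\norm{A\psi}_\infty$.

\begin{lemma}[Median]\label{lem:median}
For every profile $X$, the functional $\phi\mapsto\av{\Ds(X)}_\phi+\int\Gamma(\phi)$ has a unique minimizer among bounded measurable functions. This \emph{median} $\phi$ belongs to $\Mc$ and satisfies
\[
\av{\Bs(X)}_\phi\le2c_0\varpi/\eps .
\]
\end{lemma}

\begin{proof}
Define
\[
Y(x,r)=\int\big(2X(x-z,r)-1\big)\rho_\eps(z)\,dz,\qquad G(x,r)=\int Y(x,r+k)\theta_\kappa(k)\,dk .
\]
Both functions take values in $[-1,1]$, are nonincreasing in $r$, and have $x$-gradients bounded by $c_0/\eps$. The function $G$ is smooth. By \eqref{eq:difference} and a change of variables, the functional equals
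\[
\mathrm{const}+\int_\T\int_m^{\phi(x)}\big(\Gamma'(r)-G(x,r)\big)\,dr\,dx .
\]
The function $U=\Gamma'-G$ satisfies $\partial_rU\ge\eps$, and it has opposite signs at the two endpoints of $K'$. The minimizer is therefore the unique solution of
\begin{equation}\label{eq:median}
G(x,\phi(x))=\Gamma'(\phi(x)).
\end{equation}
It takes values in $K'$, and it is smooth by the implicit function theorem. With $q(x)=-\partial_rG(x,\phi(x))\ge0$, differentiation gives
\begin{equation}\label{eq:gradient}
\big(q+\Gamma''(\phi)\big)\nabla\phi=\nabla_xG(\cdot,\phi),\qquad\text{so that}\qquad(q+\eps)|\nabla\phi|\le c_0/\eps .
\end{equation}
This proves the first bound in \eqref{eq:bounds}.

For the second bound, note that the derivatives of $U$ of order $n$ are $O((\eps\kappa)^{-n})$ on $\T\times K'$. Differentiating $U(x,\phi(x))=0$ $j$ times expresses $\partial_rU\,D^j\phi$ through terms $\partial_x^i\partial_r^lU\prod_{s=1}^lD^{j_s}\phi$, where $i+\sum j_s=j$ and either $i\ge1$ or $l\ge2$. By induction, each term contributes to $D^j\phi$ a power of $(\eps\kappa)^{-1}$ that is at most $5j+1-4i-2l\le5j-3$. Hence $\phi\in\Mc$.

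We turn to the inequality. By (A2),
\begin{equation}\label{eq:B}
\av{\Bs(X)}_\phi=\int\theta_\kappa(k)\int_\T Y(x,\phi(x)+k)\,A(\phi+k)(x)\,dx\,dk .
\end{equation}
We replace $A(\phi+k)$ by $A\phi$, using (A3) with $g=Y(\cdot,\phi+k)$. If $Y$ is smooth, the error is at most
\[
\varpi\int\theta_\kappa(k)\int_\T\big(|\nabla_xY|-|\nabla\phi|\,\partial_rY\big)(x,\phi+k)\,dx\,dk
\le\varpi\Big(\frac{c_0}\eps+\int_\T q|\nabla\phi|\Big)\le\frac{2c_0\varpi}\eps .
\]
For general $Y$, we mollify $Y$ in $r$ while keeping $\phi$ fixed. The corresponding functions $G$ converge in $C^1_{\mathrm{loc}}$, so the same bound holds. By \eqref{eq:median} and (A1), the term that remains is
\[
\int_\T G(x,\phi)A\phi=\int_\T\Gamma'(\phi)A\phi=\int_{K'}\Gamma''(c)\Big(\int_{\{\phi>c\}}A\phi\Big)dc .
\]
It is nonpositive, by Kato's inequality applied to $\phi$ and the constant $c$.
\end{proof}

The lemma leads to a stability estimate for a very weak notion of solution.

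\begin{definition}
Let $t_*>0$, $\sigma\in(0,1]$ and $e\ge0$. A \emph{$(\sigma,e)$-solution} is a measurable curve of profiles $X(t)$, $0\le t\le t_*$, with $X(t)-\chi_0$ bounded in $L^2$, such that
\begin{equation}\label{eq:approx}
\av{\Ds(X(t))}_\phi\le\av{\Ds(X(s))}_\phi+\int_s^t\av{\Bs(X(t'))}_\phi\,dt'+e
\end{equation}
for all $\phi\in\Mc$ and all $s,t\in[0,t_*]$ with $0\le t-s\le\sigma$.
\end{definition}

\begin{proposition}[Main estimate]\label{prop:main}
Let $X_1,X_2$ be $(\sigma,e)$-solutions with $X_i(0)=\chi_{u_i}$, and let $w\in L^1(\T;K)$. For every $t\le t_*$ there is $\psi\in\Mc'$ such that
\[
\Ds(X_1(t),\psi)+\Ds(X_2(t),\psi)\le\norm{u_1-w}+\norm{u_2-w}+2\Err,
\]
where
\[
\Err=\sup_{|z|\le\eps}\norm{w(\cdot+z)-w}+(1+|K|^2)\eps+\frac{2c_0t_*\varpi}\eps+2\Lambda\sigma+\Big(2+\frac{t_*}\sigma\Big)e .
\]
\end{proposition}

If $X_i(t)=\chi_{v_i}$, the left-hand side is at least $\norm{v_1-v_2}$. Moreover, $\Err$ can be made arbitrarily small by choosing $\eps$, $\kappa$, $\sigma$ and $e$ small, in this order.

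\begin{proof}
Set
\[
\Fc(t,\phi)=\frac12\sum_{i=1}^2\av{\Ds(X_i(t))}_\phi+\int\Gamma(\phi).
\]
For $t\ge\sigma$, define the time averages
\[
\overline\Fc(t,\phi)=\frac1\sigma\int_{t-\sigma}^t\Fc(s,\phi)\,ds,\qquad
\overline X(t)=\frac1{2\sigma}\int_{t-\sigma}^t\big(X_1(s)+X_2(s)\big)\,ds .
\]
By \eqref{eq:difference}, $\overline\Fc(t,\cdot)$ differs by a constant from the functional of Lemma \ref{lem:median} for the profile $\overline X(t)$. It is therefore minimized by the median $\phi_t$ of $\overline X(t)$. Its minimum $\mu(t)$ is Lipschitz in $t$, because $\overline\Fc$ is Lipschitz in $t$ uniformly on $\Mc$. For $\delta>0$, \eqref{eq:approx} gives
\[
\mu(t+\delta)-\mu(t)\le\frac1\sigma\int_t^{t+\delta}\big(\Fc(s,\phi_t)-\Fc(s-\sigma,\phi_t)\big)ds
\le\int_t^{t+\delta}\Big(\av{\Bs(\overline X(s))}_{\phi_t}+\frac e\sigma\Big)ds .
\]
The last integrand is continuous in $s$. Letting $\delta\to0$ and using Lemma \ref{lem:median}, we find
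\begin{equation}\label{eq:mu}
\mu'(t)\le2c_0\varpi/\eps+e/\sigma\qquad\text{for a.e. }t\geq\sigma .
\end{equation}

It remains to remove the time averages. Since $|\Bs|\le\Lambda$ on $\Mc'$, we have $\Fc(t,\phi)\le\Fc(s,\phi)+\Lambda\sigma+e$ for $\phi\in\Mc$ and $0\le t-s\le\sigma$. For $t<\sigma$, let $\phi_t=\phi_0$ be the median of $(X_1(0)+X_2(0))/2$. For $t\ge\sigma$ we obtain
\[
\mu(\sigma)\le\Fc(0,\phi_0)+\Lambda\sigma+e,\qquad\Fc(t,\phi_t)\le\mu(t)+\Lambda\sigma+e,
\]
while for $t<\sigma$ we obtain $\Fc(t,\phi_t)\le\Fc(0,\phi_0)+\Lambda\sigma+e$. By minimality and the triangle inequality,
\[
\Fc(0,\phi_0)\le\Fc(0,w)\le\frac12\sum_i\norm{u_i-w}+\sup_{|z|\le\eps}\norm{w(\cdot+z)-w}+\kappa+\frac\eps2|K|^2 .
\]
Together with \eqref{eq:mu}, these inequalities give $\Fc(t,\phi_t)\le\frac12\sum_i\norm{u_i-w}+\Err$. Since $\Gamma\ge0$, at least one shift $\psi$ of $\phi_t$ has the required property.
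\end{proof}

\subsection{Construction of the semigroup}\label{sec:generation}

We use two classical facts about a Hilbert space $\Hc$ \cite[Corollaire 2.1, Th\'eor\`eme 3.1, Proposition 3.6]{Bz}. First, a monotone subset of $\Hc\times\Hc$ has a maximal monotone extension whose domain lies in the closed convex hull of the original domain. Second, a maximal monotone operator generates a continuous contraction semigroup on the closure of its domain. If $(\Phi,-Z)$ belongs to the graph of the operator, the trajectories of this semigroup satisfy
\begin{equation}\label{eq:brezis}
\norm{X(t)-\Phi}_\Hc^2\le\norm{X(s)-\Phi}_\Hc^2+2\int_s^t(X(t')-\Phi,Z)_\Hc\,dt'\qquad(s\le t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:generation}, except for uniqueness]
The implication (ii)$\Rightarrow$(iii) follows by taking $T_\tau=S_\tau$, and (iii)$\Rightarrow$(i) is Lemma \ref{lem:necessary}. We assume (i) and prove (ii).

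\emph{Step 1: a monotone operator.} Fix a compact interval $J=[m',M']\subset I$ with nonempty interior, and let $\Hc=L^2(\T\times J)$. We regard the profiles that equal $1$ below $J$ and $0$ above $J$ as a closed convex subset of $\Hc$. For $\phi\in\Cc$ and $\kappa>0$ such that $\phi\pm\kappa$ take values in $J$, set
\[
\Phi=\int\chi_{\phi+k}\,\theta_\kappa(k)\,dk,\qquad Z(x,\phi(x)+k)=\theta_\kappa(k)\,A(\phi+k)(x),
\]
with $Z=0$ for $|k|\geq\kappa$. Then $Z$ is bounded. By (A1), for every such profile $X$,
\begin{equation}\label{eq:pairing}
(X,Z)_\Hc=\int\theta_\kappa(k)\int_\T X(x,\phi+k)A(\phi+k)\,dx\,dk=\frac12\int\theta_\kappa(k)\Bs(X,\phi+k)\,dk .
\end{equation}
Two vertical shifts of $\phi$ are ordered, so (A1) also gives $(\Phi,Z)_\Hc=0$.

Let $(\Phi',Z')$ be a second pair, built from $\phi'$ and $\kappa'$. Write $\psi=\phi+k$ and $\psi'=\phi'+k'$. The set $\{\psi=\psi'\}$ is null for almost every $(k,k')$. Hence, by (A1) and Kato's inequality,
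\begin{align*}
(\Phi-\Phi',Z-Z')_\Hc&=-(\Phi,Z')_\Hc-(\Phi',Z)_\Hc\\
&=\iint\theta_\kappa(k)\theta_{\kappa'}(k')\int_{\{\psi>\psi'\}}(A\psi-A\psi')\,dx\,dk\,dk'\le0 .
\end{align*}
The pairs $(\Phi,-Z)$ thus form a monotone set. Choose a maximal extension whose domain consists of profiles. The closure of this domain contains $\chi_u$ for every $u\in L^1(\T;J)$. Let $X(t)$ be the trajectory starting from $\chi_u$.

The difference $\int\theta_\kappa(k)\Ds(X,\phi+k)\,dk-\norm{X-\Phi}_\Hc^2$ does not depend on $X$. Therefore \eqref{eq:brezis} and \eqref{eq:pairing} give
\begin{equation}\label{eq:vertical}
\int\theta_\kappa(k)\big[\Ds(X(t),\phi+k)-\Ds(X(s),\phi+k)\big]dk\le\int_s^t\!\!\int\theta_\kappa(k)\,\Bs(X(t'),\phi+k)\,dk\,dt' .
\end{equation}
Averaging over the translates of $\phi$ shows that $X$ is a $(\sigma,0)$-solution for every choice of the parameters of Section \ref{sec:median} with this $J$.

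\emph{Step 2: subgraphs remain subgraphs.} Suppose that $u$ takes values in a compact interval $K$ inside the interior of $J$. Apply Proposition \ref{prop:main} with $X_1=X_2=X$ and $w=u$. It shows that $X(t)$ is an $L^2$ limit of subgraphs. So $X(t)$ takes only the values $0$ and $1$, and we may write $X(t)=\chi_{S_tu}$. By continuity this holds for all $u\in L^1(\T;J)$. By \eqref{eq:isometry}, $(S_t)$ is a continuous contraction semigroup on $L^1(\T;J)$.

\emph{Step 3: comparison with smooth curves.} Let $\psi_t(x)$ be smooth in $(t,x)$, with values in the interior of $J$. We claim that
\begin{equation}\label{eq:smooth}
\norm{S_tu-\psi_t}\le\norm{u-\psi_0}+\int_0^t\norm{A\psi_s-\partial_s\psi_s}\,ds .
\end{equation}
Let $\kappa$ be small and let $\beta=\theta_\kappa*|\cdot|$. By \eqref{eq:vertical} with $\phi=\psi_t$, the upper right derivative of $s\mapsto\int\beta(S_su-\psi_t)$ at $s=t$ is at most
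\[
\int\beta'(S_tu-\psi_t)\,\partial_t\psi_t+\sup_{|k|\le\kappa}\norm{A(\psi_t+k)-\partial_t\psi_t} .
\]
When $\psi_t$ varies as well, the first term cancels. So the upper right derivative of the continuous function $t\mapsto\int\beta(S_tu-\psi_t)$ is bounded by the supremum alone. Integrating in time and letting $\kappa\to0$ proves \eqref{eq:smooth}.

By \eqref{eq:smooth} and continuity, all constants in $J$ are fixed by $S_t$. Hence $\int(S_tu-m')\le\int(u-m')$ and $\int(M'-S_tu)\le\int(M'-u)$, so mass is preserved. Order is then preserved too, because $2\int(u-v)^+=\norm{u-v}+\int(u-v)$.

Now let $\phi$ take values in the interior of $J$, let $g$ be smooth, and apply \eqref{eq:smooth} with $u=\phi$ and $\psi_t=\phi+tg$. We get
\[
\limsup_{t\to0}\frac{\norm{S_t\phi-\phi-tA\phi}}t\le2\norm{A\phi-g},
\]
and the right-hand side is arbitrarily small.

\emph{Step 4: removing $J$.} By Proposition \ref{prop:main}, the semigroups built on two intervals $J\subset J'$ agree on data with values in a compact subset of the interior of $J$. They therefore define a single semigroup on the functions with values in compact subsets of $I$. These functions are dense in $\Xc$, and the semigroup extends by contraction.
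\end{proof}

\subsection{Consistency and convergence}\label{sec:convergence}

In this section $(S_t)$ denotes the semigroup just constructed. We first show that the iterates of a consistent scheme are approximate solutions.

\begin{lemma}\label{lem:defect}
Let $\eta\in(0,1]$, and suppose that $\Ec_\tau<\eta$ on $\Mc'$. Then, for every $u^0_\tau\in D_\tau$ and $\sigma\le1$, the curve $\chi_{u_\tau(t)}$ is a $(\sigma,e)$-solution with
\[
e=C(1+\Lambda)\big(\sqrt\eta/\kappa+\tau\big),
\]
where $C$ depends only on $\theta$.
\end{lemma}

\begin{proof}
Let $\psi\in\Mc'$. Choose $v\in D_\tau$ such that $\norm{v-\psi}\le\eta$ and $\norm{T_\tau v-v-\tau A\psi}\le\tau\eta$. Write $u^n=T_\tau^nu^0_\tau$ and $s^n=\sgn(u^n-v)$. Since $T_\tau$ is a contraction,
\[
\norm{u^n-v}=\int s^n(u^n-T_\tau v)+\int s^n(T_\tau v-v)\le\norm{u^{n-1}-v}+\tau\int s^nA\psi+\tau\eta .
\]
The sign $s^n$ agrees with $\sgn(u^n-\psi)$ outside the sets $E^n=\{|u^n-\psi|\le\sqrt\eta\}$ and $\{|v-\psi|>\sqrt\eta\}$. The latter has measure at most $\sqrt\eta$. Summing over $n_0<n\le n_1$, we obtain
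\[
\norm{u^{n_1}-\psi}\le\norm{u^{n_0}-\psi}+2\eta+\tau\sum_{n=n_0+1}^{n_1}\Big(\Bs(\chi_{u^n},\psi)+2\Lambda\big(|E^n|+\sqrt\eta\big)+\eta\Big).
\]
This inequality no longer involves $v$. We average it over the shifts $\psi$ of $\phi\in\Mc$. The average of $|E^n|$ is at most $2\sqrt\eta\,\norm{\theta_\kappa}_\infty$.

Take $n_0=\lceil s/\tau\rceil$ and $n_1=\lceil t/\tau\rceil$, so that $(n_1-n_0)\tau\le2$. Replacing the sum of the terms $\tau\Bs$ by the integral over $[s,t]$ costs at most $2\Lambda\tau$. This gives \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lax}: consistency implies convergence]
For $\phi,\psi\in\Cc$ we have
\[
|\Ec_\tau(\phi)-\Ec_\tau(\psi)|\le\norm{\phi-\psi}+\norm{A\phi-A\psi}.
\]
So $\Ec_\tau\to0$ uniformly on the compact set $\Mc'$. By Lemma \ref{lem:defect}, $e\to0$ as $\tau\to0$ when $\eps$ and $\kappa$ are fixed.

Consistency and the density of $\Cc$ show that each $u_0\in\Xc$ is a limit of elements $u^0_\tau\in D_\tau$. Let $w$ take values in a compact interval $K\subset I$. Proposition \ref{prop:main}, applied to $\chi_{u_\tau(t)}$ and $\chi_{S_tw}$, gives
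\begin{equation}\label{eq:error}
\sup_{t\le t_*}\norm{u_\tau(t)-S_tw}\le\norm{u^0_\tau-w}+2\Err .
\end{equation}
Let $\tau$, $\sigma$, $\kappa$ and $\eps$ tend to $0$, in this order. Since $S_t$ is a contraction,
\[
\limsup_{\tau\to0}\ \sup_{t\le t_*}\norm{u_\tau(t)-S_tu_0}\le2\norm{u_0-w}.
\]
The right-hand side is arbitrarily small.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{thm:generation}]
If $A$ also generates $(S'_t)$, then $T_\tau=S'_\tau$ is a consistent monotone scheme. Its iterates converge both to $S_t$ and to $S'_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We use \eqref{eq:error} with $w=u_0$ and $\kappa=\eps^{2N+2}$. The first three terms of $\Err$ are then $O(\eps)$. Set $p=5N^2(2N+3)$. By \eqref{eq:bounds}, we have $\Lambda\le C\eps^{-p}$ and $\Ec_\tau\le C\tau^\alpha\eps^{-p}$ on $\Mc'$. Also $1/\kappa\le\eps^{-p}$.

Choose $\eps=\tau^\gamma$ with $\gamma=\alpha/(9p+4)$. For small $\tau$, Lemma \ref{lem:defect} applies with $e=C\tau^{\alpha/2}\eps^{-5p/2}\le1$. With $\sigma=\sqrt e$, the remaining terms of $\Err$ are at most $C\tau^{\alpha/4}\eps^{-9p/4}=C\eps$.
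\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lax}: convergence implies consistency]
Fix $\phi\in\Cc$, and fix $\lambda>0$ so small that $\phi-\lambda A\phi\in\Xc$. Choose $g_\tau,u^0_\tau\in D_\tau$ with $g_\tau\to\phi-\lambda A\phi$ and $u_\tau^0\to\phi$. The map $v\mapsto(\tau g_\tau+\lambda T_\tau v)/(\tau+\lambda)$ is a strict contraction of $D_\tau$. Its fixed point $v_\tau$ satisfies
\[
\frac{T_\tau v_\tau-v_\tau}\tau=z_\tau,\qquad\text{where } z_\tau=\frac{v_\tau-g_\tau}\lambda .
\]
With $\zeta_\tau=\phi-v_\tau$, we have $z_\tau=A\phi-\zeta_\tau/\lambda+o(1)$ as $\tau\to0$. It is therefore enough to prove that $\zeta_\tau\to0$.

Fix $t\in(0,\lambda)$ and let $y^n=T_\tau^nu_\tau^0-v_\tau$. By contraction, $\norm{y^n-\tau z_\tau}\le\norm{y^{n-1}}$. Since $y^n$ is a convex combination of $y^n-\tau z_\tau$ and $y^n+tz_\tau$, it follows that
\begin{equation}\label{eq:bracket}
\norm{y^n}-\norm{y^{n-1}}\le\frac\tau t\big(\norm{y^n+tz_\tau}-\norm{y^n}\big).
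\end{equation}
Let $\omega(t)=\sup_{s\le t}\norm{S_s\phi-\phi-sA\phi}$, which is $o(t)$. By convergence of the scheme, $y^n$ is within $\omega(t)+o(1)$ of $\zeta_\tau+n\tau A\phi$, uniformly for $n\tau\le t$.

Consider the convex function $\ell_\tau(s)=\norm{\zeta_\tau+sA\phi}$, whose Lipschitz constant is at most $\norm{A\phi}$. For $0\le s\le t$,
\[
\big\lVert(1-t/\lambda)\zeta_\tau+(s+t)A\phi\big\rVert\le(1-t/\lambda)\,\ell_\tau(s+t)+Ct^2\le\ell_\tau(s+t)-\frac t\lambda\norm{\zeta_\tau}+C't^2 ,
\]
and convexity gives $\ell_\tau(s+t)-\ell_\tau(s)\le\ell_\tau(2t)-\ell_\tau(t)$. Summing \eqref{eq:bracket} over $1\le n\le t/\tau$, we obtain
\[
\frac{\tau\lfloor t/\tau\rfloor}\lambda\norm{\zeta_\tau}\le\ell_\tau(2t)-2\ell_\tau(t)+\ell_\tau(0)+C't^2+3\omega(t)+o(1).
\]
Take a subsequence that realizes $\limsup\norm{\zeta_\tau}$ and along which $\ell_\tau-\ell_\tau(0)$ converges locally uniformly to a convex function $\ell$. Then
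\[
\limsup_{\tau\to0}\norm{\zeta_\tau}\le\frac\lambda t\big(\ell(2t)-2\ell(t)+\ell(0)+C't^2+3\omega(t)\big).
\]
The function $\ell$ has a right derivative at $0$, so the right-hand side tends to $0$ with $t$.
\end{proof}

\begin{remark}[Identification of the limit]\label{rem:viscosity}
By \eqref{eq:smooth}, smooth solutions of $\partial_tu=Au$ with values in $I$ are trajectories of $(S_t)$. Next, for $\delta>0$, the operator $A+\delta\Delta$ is admissible and satisfies Kato's inequality. Its trajectories starting in $L^1(\T;K)$ are $(\sigma,e)$-solutions for $A$, with $e=\delta\max_{\Mc'}\norm{\Delta\psi}$. By Proposition \ref{prop:main} and density, its semigroup converges to $(S_t)$ as $\delta\to0$. So $(S_t)$ is the vanishing viscosity limit. In particular, for smooth fluxes that are affine in $\xi$, it gives the entropy solutions of \cite{Kr,CP}.
\end{remark}

\subsection{Drifts}

Translation invariance can be relaxed at first order. Consider the following condition.
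\begin{enumerate}[({A}2$'$)]
\item For each compact interval $J\subset I$ there is $L$ such that, for all $z$ and all $\phi\in C^\infty(\T;J)$,
\[
\norm{A(\phi(\cdot+z))-(A\phi)(\cdot+z)}\le L|z|\big(1+\norm{\nabla\phi}\big).
\]
\end{enumerate}
Conditions (A1), (A2$'$) and (A3) hold for $A\phi=\dv\big(a(\phi,\nabla\phi)+b(x,\phi)\big)$ when $a\in C^1$ and $b\in C^2$.

\begin{theorem}\label{thm:drift}
Let $A\colon\Cc\to C(\T)$ be continuous and satisfy (A1), (A2$'$) and (A3). Consider a monotone scheme consistent with $A$, and data $u^0_\tau\to u_0$. Suppose that the functions $u_\tau(t)$, $t\le t_*$, all take values in one compact interval $K\subset I$. Then $u_\tau(t)$ converges in $L^1$, uniformly on $[0,t_*]$, to a limit that depends only on $A$ and $u_0$.
\end{theorem}

\begin{proof}
We compare two discrete solutions, which may come from different time steps or different schemes. Lemmas \ref{lem:necessary} and \ref{lem:defect} do not use (A2). So $A$ satisfies Kato's inequality, and both solutions define $(\sigma,e)$-solutions, with $e\to0$ as the time steps vanish. We repeat the proof of Proposition \ref{prop:main} with $\Gamma_0=0$, replacing the median by a family of quantiles.

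Fix $t\geq\sigma$, and let $G$ be associated with $\overline X(t)$. For $|\lambda|\le1/4$, the functional $\overline\Fc(t,\phi)+\lambda\int\phi$ is minimized by the solution $\phi^\lambda$ of
\[
G(x,\phi^\lambda)=\eps(\phi^\lambda-m)+\lambda .
\]
Both solutions take values in $K$, so $G$ equals $1$ and $-1$ at the lower and upper endpoints of $K'$. As in Lemma \ref{lem:median}, it follows that $\phi^\lambda\in\Mc$. Let $\mu_\lambda(t)$ be the minimum value, so that $\mu_0=\mu$, and set $\tilde\mu=2\int_{-1/4}^{1/4}\mu_\lambda\,d\lambda$.

Since the profiles are subgraphs, the triangle inequality gives $\norm{\phi-\phi'}\le\overline\Fc(t,\phi)+\overline\Fc(t,\phi')$. Hence $|\lambda|\norm{\phi^\lambda-\phi^0}\le\frac12\overline\Fc(t,\phi^\lambda)$, and
\[
\frac\mu2\le\frac12\overline\Fc(t,\phi^\lambda)\le\mu_\lambda-\lambda\int\phi^0\le\mu .
\]
We deduce that $\mu/2\le\tilde\mu\le\mu$ and that $\norm{\phi^{-1/4}-\phi^{1/4}}\le4\mu$. Differentiating the equation for $\phi^\lambda$ in $x$ and in $\lambda$ gives $|\nabla\phi^\lambda|\le-(c_0/\eps)\,\partial_\lambda\phi^\lambda$. Consequently,
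\begin{equation}\label{eq:tv}
\eps\int_{-1/4}^{1/4}\norm{\nabla\phi^\lambda}\,d\lambda\le4c_0\mu\le8c_0\tilde\mu .
\end{equation}

The estimate of $\av{\Bs}_{\phi^\lambda}$ in Lemma \ref{lem:median} changes in two places. By (A2$'$), the identity \eqref{eq:B} holds up to an error $L\eps(1+\norm{\nabla\phi^\lambda})$. By (A1) and Kato's inequality, the final term is
\[
\eps\int_{K'}\Big(\int_{\{\phi^\lambda>c\}}A\phi^\lambda\Big)dc\le\eps\int_{K'}\norm{Ac}\,dc\le C\eps .
\]
The argument for \eqref{eq:mu} now applies to each $\mu_\lambda$. Integrating in $\lambda$ and using \eqref{eq:tv}, we get
\[
\tilde\mu'\le16c_0L\,\tilde\mu+C\eps+2c_0\varpi/\eps+e/\sigma .
\]
We apply Gr\"onwall's lemma and finish as in Proposition \ref{prop:main}, with $w=u_0$. The distance between the two solutions is at most a constant times the sum of $\Err$ and of their initial distances to $u_0$. This constant does not depend on $\eps$, $\kappa$, $\sigma$ or the time steps. Both assertions follow.
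\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Differential operators}

For differential operators, admissibility follows from the existence of a consistent monotone scheme.

\begin{theorem}\label{thm:local}
Let $A\phi=F(\phi,D\phi,\dots,D^n\phi)$ for $\phi\in\Cc$, with $F$ smooth. Suppose that a monotone scheme is consistent with $A$. Then $A\phi=\dv a(\phi,\nabla\phi)$, where $a$ is smooth and monotone in its second argument. The scheme converges to the semigroup generated by $A$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:necessary}, $A$ satisfies (A1) and Kato's inequality. We may assume $n\ge2$.

\emph{The operator has second order.} Suppose that $\phi\le\psi$, with equality at $x_0$ only. Apply Kato's inequality to $\phi+s$ and $\psi$, for small $s>0$ outside a countable set. The open sets $\{\phi+s>\psi\}$ shrink to $x_0$ as $s\to0$, so $A\phi(x_0)\le A\psi(x_0)$. Such a pair can realize any two $n$-jets at $x_0$ that have the same value and gradient and strictly ordered Hessians. By continuity, $F=F(r,\xi,Q)$ depends only on the $2$-jet, and it is nondecreasing in the Hessian $Q$.

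\emph{The operator is quasilinear.} By (A1), the Euler--Lagrange expression
\begin{equation}\label{eq:EL}
F_r-\partial_i\big[F_{\xi_i}\big]+\partial_i\partial_j\big[F_{Q_{ij}}\big]
\end{equation}
vanishes along every $\phi\in\Cc$. Let $\delta_v$ denote the derivative in $Q$ along $v\otimes v$, for $v\in\R^d$. The fourth-order terms of \eqref{eq:EL} give $\delta_v^2F=0$. Thus the nonnegative function $\delta_wF$ is affine along every line with direction $v\otimes v$, and so it is constant along that line. These directions span the symmetric matrices. Hence $F=B(r,\xi):Q+c(r,\xi)$, with $B$ symmetric and nonnegative.

\emph{The operator is a divergence.} Let indices after a comma denote derivatives in $\xi$. The part of \eqref{eq:EL} that is quadratic in $Q$ gives
\[
B_{ij,kl}\,(Q_{ik}Q_{jl}-Q_{ij}Q_{kl})=0 .
\]
Taking $Q=v\otimes v+w\otimes w$ shows that $W(v,w,v,w)=0$, where
\[
W_{ijkl}=B_{ik,jl}+B_{jl,ik}-B_{il,jk}-B_{jk,il}.
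\]
The tensor $W$ has the symmetries of a curvature tensor, so $W=0$. This is Saint-Venant's compatibility condition. It allows us to solve $\Omega_{ij,k}=B_{ik,j}-B_{jk,i}$ with $\Omega(r,0)=0$, and the solution $\Omega$ is antisymmetric. Since $B_{ij,k}+\Omega_{ij,k}$ is symmetric in $j$ and $k$, we can then solve $a^0_{i,j}=B_{ij}+\Omega_{ij}$ with $a^0(r,0)=0$.

The difference $A\phi-\dv a^0(\phi,\nabla\phi)=c^1(\phi,\nabla\phi)$ is of first order and always has zero integral. Its Euler--Lagrange equation shows that $c^1$ is affine in $\xi$, and constant functions give $c^1(r,0)=0$. So $c^1=b'(r)\cdot\xi$ for a smooth $b$, and we take $a=a^0+b$. The symmetric part of $\partial_\xi a$ is $B\ge0$, so $a$ is monotone. Example \ref{ex:quasilinear} and Theorem \ref{thm:lax} complete the proof.
\end{proof}

\subsection{JKO schemes}

Take $I=(0,\infty)$. Let $f\colon[0,\infty)\to\R$ be continuous, strictly convex and superlinear, and smooth on $(0,\infty)$. We consider two families of costs $\Tc_\tau$. Below, $\pi$ ranges over the couplings of $u$ and $\nu$.

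\paragraph{Standard optimal transport.}
Let $h\colon\R^d\to\R$ be convex and superlinear, with convex conjugate $h^*\in C^2$. Set
\[
c_\tau(x,y)=\min_{n\in\mathbb Z^d}\tau h\Big(\frac{x-y+n}\tau\Big),\qquad\Tc_\tau(u,\nu)=\inf_\pi\iint c_\tau\,d\pi .
\]
The corresponding operator is
\[
A\phi=\dv\big(\phi\,\nabla h^*(\nabla f'(\phi))\big).
\]

\paragraph{Entropic optimal transport.}
Let
\[
\Lc g=Q_0:D^2g+\mathrm{p.v.}\!\int\big(g(\cdot+z)-g\big)\,\mathsf n(dz),
\]
where $Q_0\ge0$ and $\mathsf n$ is a symmetric measure on $[-\frac12,\frac12]^d$ with $\int|z|^2\,\mathsf n(dz)<\infty$. Assume that $P_\tau=e^{\tau\Lc}$ has a positive continuous kernel $p_\tau(x-y)$. This holds for the Laplacian and for its fractional powers. Set
\[
\Tc_\tau(u,\nu)=\inf_\pi\iint\pi\Big(\log\frac\pi{p_\tau}-1\Big)dx\,dy .
\]
This is the entropic cost with ground cost $-\log p_\tau$, regularization parameter $1$ and Lebesgue reference measures. With $g_+(r)=re^{f'(r)}$ and $g_-(r)=e^{-f'(r)}$, the corresponding operator is
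\[
A\phi=g_-(\phi)\,\Lc g_+(\phi)-g_+(\phi)\,\Lc g_-(\phi).
\]

\medskip
We use the following result of L\'eger and Sylvestre \cite[Theorem 1.3 and Section 3.3]{LS}. For a standard or entropic cost with continuous ground cost on compact metric spaces, and for $f$ as above, the minimizer in \eqref{eq:jko} exists, is unique, and is an order-preserving function of the datum. We apply it to bounded densities $u$, for which the minimum is finite, and we denote the minimizer by $T_\tau u$.

The map $T_\tau$ preserves mass. By uniqueness and translation invariance it fixes constants, so it preserves boundedness. It is therefore a monotone scheme on $D_\tau=L^\infty(\T;[0,\infty))$.

\begin{theorem}[Convergence of JKO schemes]\label{thm:jko}
In both cases, $A$ generates a semigroup $(S_t)$ on the nonnegative integrable functions, and the JKO scheme converges to it.

Suppose moreover that $u^0_\tau=u_0\in BV(\T)$ takes values in a compact subset of $(0,\infty)$. Then the error is $O(\tau^\gamma)$ on bounded time intervals, for some $\gamma>0$. In the standard case we assume for this that, for some $\alpha\in(0,1]$ and some $N$,
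\begin{equation}\label{eq:holder}
|D^2h^*(\xi)-D^2h^*(\xi')|\le C(1+|\xi|+|\xi'|)^N|\xi-\xi'|^\alpha .
\end{equation}
\end{theorem}

Condition \eqref{eq:holder} holds for $h(z)=|z|^q/q$ with $1<q\le2$. By Theorems \ref{thm:generation}, \ref{thm:lax} and \ref{thm:rate}, we only have to check admissibility and consistency, with polynomial bounds for the rate.

\begin{proof}[Proof in the standard case]
The flux $a(r,\xi)=r\nabla h^*(f''(r)\xi)$ is $C^1$, so $A$ is admissible by Example \ref{ex:quasilinear}. Given $\phi\in\Cc$, set
\[
p=f'(\phi),\qquad V=\nabla h^*(\nabla p),\qquad\Theta=\mathrm{id}+\tau V .
\]
When $\tau\norm{DV}_\infty\le1/2$, the map $\Theta$ is a diffeomorphism of $\R^d$ and of $\T$. Let $v=\Theta_\#\phi$. We claim that $T_\tau v=\phi$.

For $x\in\R^d$, the function $y\mapsto\tau h((x-y)/\tau)+p(y)$ attains its minimum on $\R^d$. A minimizer satisfies $\nabla p(y)\in\partial h((x-y)/\tau)$, that is, $y=\Theta^{-1}(x)$. Hence, for every competitor $\nu$,
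\[
\Tc_\tau(v,\nu)+\int p\,\nu\ge\int\min_y\big(c_\tau(x,y)+p(y)\big)v(x)\,dx\ge\Tc_\tau(v,\phi)+\int p\,\phi .
\]
Together with $f(\nu)\ge f(\phi)+p\,(\nu-\phi)$, this proves the claim.

The identity $v(\Theta(y))\det D\Theta(y)=\phi(y)$ and the uniform continuity of $DV$ give $v=\phi-\tau\dv(\phi V)+o(\tau)$, uniformly on $\T$. So the scheme is consistent.

Now assume \eqref{eq:holder}, and let $\phi$ take values in a fixed compact interval $J\subset I$. The same expansion gives $\Ec_\tau(\phi)\le C\tau^\alpha(1+\norm\phi_{C^3})^{N'}$ for some $N'$. If $\tau\norm{DV}_\infty>1/2$, this bound still holds, after increasing $N'$, by taking $v$ constant. The bounds on $A$ and $\varpi$ in Theorem \ref{thm:rate} follow from the polynomial growth of $D^2h^*$.
\end{proof}

\begin{proof}[Proof in the entropic case]
The operator $A$ is continuous, commutes with translations, and satisfies (A1) because $\Lc$ is symmetric. With $\Xi(r,s)=g_-(r)g_+(s)-g_+(r)g_-(s)$, we have
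\[
A\phi=\dv\big((1+2\phi f''(\phi))Q_0\nabla\phi\big)+\mathrm{p.v.}\!\int\Xi\big(\phi,\phi(\cdot+z)\big)\,\mathsf n(dz).
\]
The first term is covered by Example \ref{ex:quasilinear}. Since $\Xi$ is antisymmetric, the integral of the second term against a smooth $g$ equals
\[
-\frac12\iint\big(g(x+z)-g(x)\big)\,\Xi\big(\phi(x),\phi(x+z)\big)\,\mathsf n(dz)\,dx .
\]
The function $\Xi$ is smooth and vanishes on the diagonal, so $|\Xi(r+k,s+k)-\Xi(r,s)|\le C|k||r-s|$ on compact sets. Thus (A3) holds with $\varpi_{J,R}(\kappa)=C\kappa R$, and $A$ is admissible.

Let $\phi\in\Cc$. Since $g_+'>0$, we may define
\[
\nu=g_+^{-1}\big(P_\tau g_+(\phi)\big),\qquad\pi(x,y)=g_+(\phi(x))\,g_-(\nu(y))\,p_\tau(x-y).
\]
The second marginal of $\pi$ is $g_-(\nu)g_+(\nu)=\nu$, and the first is $v=g_+(\phi)P_\tau g_-(\nu)$. Let $\pi'$ be a coupling of $v$ and a competitor $\nu'$. The inequality $\pi'(\log(\pi'/\pi)-1)\ge-\pi$ gives
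\[
\iint\pi'\Big(\log\frac{\pi'}{p_\tau}-1\Big)+\int f'(\nu)\,\nu'\ge\int v\log g_+(\phi)-\iint\pi ,
\]
with equality for $\pi'=\pi$. By convexity of $f$, we conclude that $T_\tau v=\nu$. Moreover,
\[
T_\tau v-v=g_-(\nu)\,(P_\tau-1)g_+(\phi)-g_+(\phi)\,(P_\tau-1)g_-(\nu).
\]
Suppose that $\phi$ takes values in a fixed compact interval $J\subset I$. Then so does $\nu$, and $\norm{\nu-\phi}_{C^4}\le C\tau(1+\norm\phi_{C^6})^{N'}$ for some $N'$. Since $\norm{P_\tau g-g-\tau\Lc g}_\infty\le C\tau^2\norm g_{C^4}$, we obtain
\[
\Ec_\tau(\phi)\le C\tau(1+\norm\phi_{C^6})^{N''}
\]
for some $N''$. Finally, $\norm{A\phi}_\infty\le C(1+\norm\phi_{C^2})^2$. This proves consistency and the hypotheses of Theorem \ref{thm:rate}.
\end{proof}

\end{document}
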